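# Adaptive Filters for Noisy Matrix Completion: The Minimax Entrywise Error without Spectral Assumptions

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the recovery of an $n\times n$ matrix of rank $r$ and incoherence $\mu$ from entries revealed with probability $p$, in Gaussian noise of level $\sigma$. Nothing is assumed about its singular values. The first result is a polynomial-time estimator with entrywise error $O\big(\sigma\sqrt{\mu r(\mu r+\log n)/(np)}\big)$, valid once $np\ge C(\mu r+\log n)\log^2n$. The second is a lower bound which matches this error up to an absolute constant for $2\le\mu r\le\sqrt n$. A fast version of the estimator runs in time $\tilde O(r)$ per observation. The method carries adaptive filtering, with optimization stopped at statistical accuracy, from signal denoising to matrices.

## 1 Introduction

The problem studied here is noisy matrix completion. A matrix $M\in\mathbb R^{n\times n}$ must be estimated from
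$$y_{ij}=M_{ij}+\sigma\zeta_{ij},\qquad (i,j)\in\Omega. \tag{1}$$
Each pair belongs to $\Omega$ independently with probability $p$, the $\zeta_{ij}$ are independent standard Gaussians, and $p,\sigma$ are known. Let $P,Q$ be the orthogonal projectors on the column and row spaces of $M$. For $1\le r\le\rho^2\le n$, we assume that $M$ belongs to
$$\mathcal M(r,\rho)=\Big\{M:\ \operatorname{rank}M\le r,\ \ \max_i\|Pe_i\|^2\le\frac{\rho^2}n,\ \ \max_j\|Qe_j\|^2\le\frac{\rho^2}n\Big\}.$$
In the customary notation, $\rho^2=\mu r$.

Without noise, nuclear norm minimization recovers $M$ when $np\gtrsim\mu r\log^2n$, whatever its singular values [C15], and this is nearly necessary [CT10]. The guarantees with noise are weaker. The Frobenius bound of [CP10] has order $\sigma n^{3/2}$, against the oracle rate $\sigma\sqrt{nr/p}$. Those of [KLT11, NW12] involve the size of the entries of $M$ and do not vanish with $\sigma$. The same holds for the entrywise bounds of [AFWZ20] and of [TV25], which removes gap and conditioning assumptions.

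Entrywise errors proportional to $\sigma$ are obtained in [CCFMY20]. That work requires $np\gtrsim\kappa^4\mu^2r^2\log^3n$, where $\kappa$ is the condition number, and all nonzero singular values must lie well above the noise. It leaves the dependence on $r$ and $\kappa$ as an open problem. Fast algorithms that avoid polynomial dependence on $\kappa$ appear in [HW14, JaN15, KLLST23]. Under standard incoherence, the last of these uses $nr^{2+o(1)}$ samples and $nr^{3+o(1)}$ time, up to logarithms.

Is noisy completion possible at the noiseless sample size, with error proportional to $\sigma$ and no spectral assumption? If so, what is the best entrywise error? We answer both questions. When $np\ge C(\rho^2+\log n)\log^2n$ and $2\le\rho^2\le\sqrt n$, the minimax entrywise error over $\mathcal M(r,\rho)$ has order
$$\sigma\rho\sqrt{\frac{\rho^2+\log n}{np}}, \tag{2}$$
and it is attained in polynomial time.

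The approach comes from Ostrovskii and Harchaoui [OH18], who build on [JuN09, HJNO15]; see also [O24]. They denoise a signal with a filter fitted to the data under an $\ell_1$-penalty on its spectrum, and they compute the filter only to statistical accuracy. We replace convolution with left multiplication, so the penalty becomes the nuclear norm of the filter. Three features make this work:

- *Commutation.* A fitted left filter commutes with the oracle right filter $Q$. This turns bounds on residuals into bounds on entries.
- *Cheap iterations.* The filter has rank at most $r$, and the data matrix is sparse plus low-rank.
- *Coarse optimization.* After $O(\log n)$ iterations, the approximate filter has the same guarantee as the exact one.

Several other ingredients are borrowed. Stagewise refinement and expansion in powers of the noise are used in [JaN15], and leave-one-out arguments in [AFWZ20]. Tracking row, column and entry norms together is the idea of [C15]. Alternating ridge steps appear in [HMLZ15], and fitted row and column weights in [AAHIW21]. We also recall recent work on the noiseless problem that obtains linear dependence on $r$ for nonconvex methods by a multiscale residual scheme. We could not verify that reference, and we claim no priority for the case $\sigma=0$.

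**Outline.** Section 2 collects probabilistic tools, Section 3 describes the algorithms, and Section 4 states the guarantees and lower bounds. Background and proofs are in the appendices. There are no numerical experiments.

**Notation.** We assume $n\ge16$ and put
$$\ell=\log n,\qquad \nu_0=\rho^2/n,\qquad \nu=(\rho^2+\ell)/n .$$
The operator, Frobenius and nuclear norms are $\|\cdot\|,\|\cdot\|_F,\|\cdot\|_*$. The largest absolute entry is $\|\cdot\|_\infty$, and the largest Euclidean norm of a row is $\|\cdot\|_{2,\infty}$. Errors are tracked in the norm
$$\|E\|_\nu=\max\Big\{\|E\|,\ \frac{\|E\|_{2,\infty}}{\sqrt\nu},\ \frac{\|E^\top\|_{2,\infty}}{\sqrt\nu},\ \frac{\|E\|_\infty}{\nu}\Big\}.$$
The columns of $U,V$ are the singular vectors of $M$, so $P=UU^\top$ and $Q=VV^\top$. The map $\Pi_\Omega$ zeroes the entries outside $\Omega$. The letter $C$ denotes absolute constants, and $\tilde O$ hides logarithms of $n$ and of the signal-to-noise ratio.

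**Estimators.** Given a matrix $Y$, we use estimators $\widehat\Phi Y$ with one of two fitted filters:
$$\widehat\Phi\in\operatorname{Argmin}_\Phi\ \tfrac12\|Y-\Phi Y\|_F^2+\lambda^2\|\Phi\|_*, \tag{Pen}$$
$$\widehat\Phi=\operatorname{argmin}_\Phi\ \|Y-\Phi Y\|_F^2+\tau^2\|\Phi\|_F^2. \tag{Ridge}$$
By the optimality conditions, (Pen) is solved by the filter with eigenvalues $(1-\lambda^2/s_i^2)_+$ in the left singular basis of $Y$, where $s_1\ge s_2\ge\dots$ are the singular values of $Y$. We always take this solution.

## 2 Tools from Probability

### 2.1 Concentration

**(T1)** [Tr12] Let $Z_k$ be independent centered $d_1\times d_2$ matrices with $\|Z_k\|\le R$. Suppose $v$ bounds both $\|\sum\mathbf EZ_kZ_k^\top\|$ and $\|\sum\mathbf EZ_k^\top Z_k\|$. Then $\|\sum Z_k\|\le C(\sqrt{vt}+Rt)$ with probability at least $1-(d_1+d_2)e^{-t}$.

**(T2)** An $L$-Lipschitz function of a standard Gaussian vector exceeds its mean by $Lt$ with probability at most $e^{-t^2/2}$.

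**(T3)** [BvH16] If $A$ is $n\times n$ with independent entries $A_{ij}\sim\mathcal N(0,b_{ij}^2)$, then $\mathbf E\|A\|\le C(\|b\|_{2,\infty}+\|b^\top\|_{2,\infty}+\sqrt\ell\,\|b\|_\infty)$.

**(T4)** [E88] A standard Gaussian $r\times r$ matrix has least singular value below $\epsilon$ with probability at most $\epsilon\sqrt r$.

### 2.2 Information Percolation

Place independent uniform signs $x_u$ on the vertices of a finite graph. Each edge $e=uw$ independently draws a number $\eta_e\in[0,1]$, independent of the signs. It then reports $\eta_e$ and a sign which equals $x_ux_w$ with probability $(1+\eta_e)/2$.

**Lemma 2.1** ([AB20]; see also [PW20]). *For any vertices $u,w$, the quantity $\mathbf E\big(\mathbf E[x_ux_w\mid\text{reports}]^2\big)$ is at most the probability that $u$ and $w$ are connected when each edge is kept independently with probability $\mathbf E\eta_e^2$.*

## 3 Algorithmic Implementation

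**Splitting the Data.** Take positive weights $f_1,\dots,f_K$ with sum 1. We turn (1) into $K$ independent batches $(\Omega_k,y^k)$, where batch $k$ has sampling probability $f_kp$ and noise variance $\sigma^2/f_k$. Both steps are standard.

For the masks, let $\pi=1-\prod_k(1-f_kp)\le p$. Keep each pair of $\Omega$ with probability $\pi/p$. Draw its memberships in $\Omega_1,\dots,\Omega_K$ from the product of the Bernoulli$(f_kp)$ laws, conditioned on at least one membership. The unconditional law of the memberships is then this product law.

For the values, draw independent $g_k\sim\mathcal N(0,\sigma^2/f_k)$ for each pair, and set $y^k_{ij}=y_{ij}+g_k-\sum_lf_lg_l$. The resulting errors are jointly Gaussian with covariance $\operatorname{diag}(\sigma^2/f_k)$.

**Computation of the Filter.** Put $J=2\lceil\log_2n\rceil+1$ and $m=\lceil8\log_2n\rceil$. Write $Y_t=Y$ for odd $t$ and $Y_t=Y^\top$ for even $t$.

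> **Algorithm 1: Approximate solution of (Pen).** Input: $Y,r,\lambda$.
>
> 1. Draw a standard Gaussian $G\in\mathbb R^{n\times r}$. Let $X_0\in\mathbb R^{n\times r}$ have orthonormal columns whose span contains the range of $(Y^\top Y)^mG$.
> 2. For $t=1,\dots,J$, put $Z_t=Y_tX_{t-1}$ and $X_t=Z_tS_t$, where $S_tS_t^\top=(Z_t^\top Z_t+\lambda^2I)^{-1}$ is a Cholesky factorization.
> 3. Return $X_JX_J^\top Y$ in factored form.

**Refinement.** Each batch corrects the previous estimate, and the corrected matrix is filtered. Let $C_0$ be the constant of Lemma 4.2 below. Use the weights
$$f_{K-j}=\frac1{2K}+\frac{K+1}{2K(j+1)(j+2)},\qquad 0\le j<K,$$
which sum to 1.

> **Algorithm 2: Completion.** Input: the data, $r,\rho,K$, a matrix $M_0$, and a number $\Delta_0>0$.
>
> 1. Split the data into $K$ batches.
> 2. For $k=1,\dots,K$:
>    - put $Y=M_{k-1}+(f_kp)^{-1}\Pi_{\Omega_k}(y^k-M_{k-1})$;
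>    - put $\delta_k=\Delta_{k-1}/100+C_0\sigma\sqrt{n/p}/f_k$ and $\Delta_k=50\delta_k$;
>    - let $M_k$ be the output of Algorithm 1 with $\lambda=2\delta_k$.
> 3. Solve (Ridge) with $Y=M_K$ and $\tau=\Delta_K\sqrt{\nu/\nu_0}$. Return $M_K$ and $\widetilde M=\widehat\Phi M_K$.

**Cost.** Suppose $M_0=0$. Multiplying $Y$ by an $n\times r$ matrix costs $O(|\Omega_k|r+nr^2)$, and each stage uses $O(\ell)$ such products. Step 3 costs $O(nr^2)$ in factored form, and splitting costs $O(K|\Omega|)$. When $np\ge rK$, the expected total is $O\big(pn^2(r\ell+K)\big)$ arithmetic operations.

## 4 Theoretical Analysis

All statements are proved in Appendix B. Throughout, $M\in\mathcal M(r,\rho)$.

### 4.1 Bounds on Absolute Accuracy

For an $n\times n$ matrix $W$, put
$$N=\begin{pmatrix}0&W\\W^\top&0\end{pmatrix},\qquad B=\begin{pmatrix}U&0\\0&V\end{pmatrix}.$$
Call $W$ *$\delta$-regular* if $\|W\|\le\delta$ and $\|N^kB\|_{2,\infty}\le\sqrt\nu\,\delta^k$ for $0\le k\le J$. The first result is deterministic and does not involve the singular values of $M$.

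**Proposition 4.1.** *Let $Y=M+W$ with $W$ $\delta$-regular, $\delta>0$, and let $\lambda=2\delta$. Run step 2 of Algorithm 1 from any $X_0$ satisfying*
$$\|X_0\|\le1,\qquad Y(I-X_0X_0^\top)Y^\top\preceq\lambda^2I. \tag{3}$$
*Then $\|X_JX_J^\top Y-M\|_\nu\le50\delta$. The exact solution of (Pen) obeys the same bound.*

The next two lemmas supply its hypotheses.

**Lemma 4.1.** *With probability at least $1-n^{-10}$, step 1 of Algorithm 1 gives $\|Y(I-X_0X_0^\top)\|\le2s_{r+1}(Y)$.*

**Lemma 4.2.** *There is an absolute constant $C_0\ge1$ with the following property. Fix $E$ with $\|E\|_\nu\le\Delta$, and let $\nu\ell\le q\le1$. Let*
$$W_{ij}=(\xi_{ij}/q-1)E_{ij}+\varsigma\,\xi_{ij}g_{ij}/q,$$
*where the $\xi_{ij}\sim\mathrm{Bernoulli}(q)$ and $g_{ij}\sim\mathcal N(0,1)$ are all independent. With probability at least $1-n^{-10}$, $W$ is $\delta$-regular for every*
$$\delta\ge C_0\big(\Delta\sqrt{\nu\ell/q}+\varsigma\sqrt{n/q}\big).$$

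The last filtering step improves the entrywise bound when $\rho^2$ is smaller than $\ell$.

**Lemma 4.3.** *If $\|Y-M\|_\nu\le\Delta$, then (Ridge) with $\tau=\Delta\sqrt{\nu/\nu_0}$ gives $\|\widehat\Phi Y-M\|_\infty\le8\Delta\sqrt{\nu\nu_0}$.*

Together, these statements give the accuracy of Algorithm 2.

**Theorem 4.1.** *Suppose $np\ge CK(\rho^2+\ell)\ell$, and $M_0$ is a fixed matrix with $\|M_0-M\|_\nu\le\Delta_0$. With probability at least $1-n^{-8}$,*
$$\|M_K-M\|_\nu\le\Delta_K\le2^{-K}\Delta_0+C\sigma\sqrt{n/p},\qquad\|\widetilde M-M\|_\infty\le8\Delta_K\sqrt{\nu\nu_0}.$$

### 4.2 Statistical Accuracy and Complexity Bounds

**Theorem 4.2.** *Let $\sigma>0$. In each of the two cases below, with probability at least $1-n^{-7}$,*
$$\|M_K-M\|\le C\sigma\sqrt{\frac np},\qquad\|M_K-M\|_F\le C\sigma\sqrt{\frac{nr}p},\qquad\|\widetilde M-M\|_\infty\le C\sigma\rho\sqrt{\frac{\rho^2+\ell}{np}}.$$

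1. *A bound $\Delta_0\ge\|M\|$ is given, $M_0=0$, $K=\big\lceil\log_2\big(2+\frac{\Delta_0}{\sigma\sqrt{n/p}}\big)\big\rceil$, and $np\ge CK(\rho^2+\ell)\ell$. The expected running time is $O\big(pn^2(r\ell+K)\big)$.*
2. *Only $np\ge C(\rho^2+\ell)\ell^2$ is assumed. Here $M_0$ is computed from half of the data by nuclear norm minimization, and Algorithm 2 is run on the other half with $K=O(\ell)$. The running time is polynomial.*

**Complexity Bound.** In case 1, the smallest admissible sample has size $\tilde O(\mu rn)$, and the running time is then $\tilde O(\mu r^2n)$. Up to logarithms, this is the cost of directly evaluating a rank-$r$ factorization on $\Omega$. In case 2, the sample size does not depend on the magnitude of $M$ at all.

### 4.3 Lower Bounds

Let $L$ be the smallest positive integer with $\rho^4\le16^{L-1}n$. Thus $L=1$ when $\rho^2\le\sqrt n$, and $L\le2+\ell$ always.

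**Theorem 4.3.** *Let $\rho^2\ge2$. If $L\ge2$, assume also $r\ge L$ and $p\le1/2$. For every estimator $\widehat M$, there is $M\in\mathcal M(r,\rho)$ such that, with probability at least $1/8$,*
$$\|\widehat M-M\|_\infty\ge\frac{\sigma}{4\sqrt{np}}\max\Big\{\rho\sqrt\ell,\ \frac{\rho^2}{L^{3/2}}\Big\}.$$

Theorems 4.2 and 4.3 establish (2).

**Discussion: the price of adaptation.** An oracle that knows $Q$ attains the entrywise error $\sigma\rho\sqrt{\ell/(np)}$; see Appendix A. Not knowing $Q$ therefore costs a factor of order $\sqrt{1+\mu r/\log n}$ when $\mu r\le\sqrt n$. The loss comes from components whose singular values lie near the noise level, which the assumptions of [CCFMY20] exclude.

**Discussion: what remains open.** For $\rho^2>\sqrt n$, the upper and lower bounds differ by at most $O(\log^{3/2}n)$, under the extra conditions of Theorem 4.3. We treat only square matrices and Gaussian noise of known level. Our estimator differs from the nuclear-norm-penalized least squares of [CCFMY20], and we make no claim about the latter.

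## References

- [AAHIW21] D. Arkhangelsky, S. Athey, D. Hirshberg, G. Imbens, S. Wager. Synthetic difference-in-differences. *Amer. Econ. Rev.*, 2021.
- [AB20] E. Abbe, E. Boix-Adserà. An information-percolation bound for spin synchronization on general graphs. *Ann. Appl. Probab.*, 2020.
- [AFWZ20] E. Abbe, J. Fan, K. Wang, Y. Zhong. Entrywise eigenvector analysis of random matrices with low expected rank. *Ann. Statist.*, 2020.
- [BvH16] A. Bandeira, R. van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. *Ann. Probab.*, 2016.
- [C15] Y. Chen. Incoherence-optimal matrix completion. *IEEE Trans. Inf. Theory*, 2015.
- [CCFMY20] Y. Chen, Y. Chi, J. Fan, C. Ma, Y. Yan. Noisy matrix completion: understanding statistical guarantees for convex relaxation via nonconvex optimization. *SIAM J. Optim.*, 2020.
- [CP10] E. Candès, Y. Plan. Matrix completion with noise. *Proc. IEEE*, 2010.
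- [CT10] E. Candès, T. Tao. The power of convex relaxation: near-optimal matrix completion. *IEEE Trans. Inf. Theory*, 2010.
- [E88] A. Edelman. Eigenvalues and condition numbers of random matrices. *SIAM J. Matrix Anal. Appl.*, 1988.
- [G11] D. Gross. Recovering low-rank matrices from few coefficients in any basis. *IEEE Trans. Inf. Theory*, 2011.
- [HJNO15] Z. Harchaoui, A. Juditsky, A. Nemirovski, D. Ostrovsky. Adaptive recovery of signals by convex optimization. *COLT*, 2015.
- [HMLZ15] T. Hastie, R. Mazumder, J. Lee, R. Zadeh. Matrix completion and low-rank SVD via fast alternating least squares. *JMLR*, 2015.
- [HMT11] N. Halko, P.-G. Martinsson, J. Tropp. Finding structure with randomness. *SIAM Rev.*, 2011.
- [HW14] M. Hardt, M. Wootters. Fast matrix completion without the condition number. *COLT*, 2014.
- [JaN15] P. Jain, P. Netrapalli. Fast exact matrix completion with finite samples. *COLT*, 2015.
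- [JuN09] A. Juditsky, A. Nemirovski. Nonparametric denoising of signals with unknown local structure, I. *Appl. Comput. Harmon. Anal.*, 2009.
- [KLLST23] J. Kelner, J. Li, A. Liu, A. Sidford, K. Tian. Matrix completion in almost-verification time. *FOCS*, 2023.
- [KLT11] V. Koltchinskii, K. Lounici, A. Tsybakov. Nuclear-norm penalization and optimal rates for noisy low-rank matrix completion. *Ann. Statist.*, 2011.
- [NW12] S. Negahban, M. Wainwright. Restricted strong convexity and weighted matrix completion. *JMLR*, 2012.
- [O24] D. Ostrovskii. Near-optimal and tractable estimation under shift-invariance. arXiv:2411.03383.
- [OH18] D. Ostrovskii, Z. Harchaoui. Efficient first-order algorithms for adaptive signal denoising. arXiv:1803.11262.
- [PW20] Y. Polyanskiy, Y. Wu. Application of the information-percolation method to reconstruction problems on graphs. *Math. Stat. Learn.*, 2020.
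- [Tr12] J. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.*, 2012.
- [TV25] B. Tran, V. Vu. Fast exact recovery of noisy matrix from few entries: the infinity norm approach. 2025.

## A Background

**Adaptive signal denoising.** Suppose an unknown filter $\varphi^o$ of small norm reproduces a signal $x$. Since convolutions commute, any fitted filter $\widehat\varphi$ satisfies
$$x-\widehat\varphi*x=\varphi^o*(x-\widehat\varphi*x).$$
A bound on the residual thus becomes a pointwise bound, with a gain from the norm of $\varphi^o$. The analysis in [OH18] uses this identity, with an extra term for the bias of $\varphi^o$. Its matrix counterparts are
$$(I-\Phi)M=\big[(I-\Phi)M\big]Q,\qquad M(I-\Psi)=P\big[M(I-\Psi)\big]. \tag{4}$$
Each use of (4) gains a factor $\sqrt{\nu_0}$.

**The oracle benchmark.** If $V$ is known, regress each observed row on the corresponding rows of $V$. When $p\ge C\nu\ell$, (T1) shows that all the Gram matrices dominate $pI/2$ with high probability. Given $\Omega$, each entry then has a centered Gaussian error of variance at most $2\sigma^2\nu_0/p$. The maximal error is therefore $O\big(\sigma\rho\sqrt{\ell/(np)}\big)$.

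## B Technical proofs

**Proof of Lemma 2.1.** We recall the argument of [AB20]. Fix an edge $e$, and let $x_e$ be the product of its endpoint signs. Condition on $\eta_e=\eta$ and on the other reports. Let $a,b,c$ be the conditional means of $x_ux_w$, $x_e$ and $x_ux_wx_e$.

After the report of $e$, the posterior mean of $x_ux_w$ equals $(a\pm\eta c)/(1\pm\eta b)$ with probability $(1\pm\eta b)/2$. Its second moment is
$$a^2+\frac{\eta^2(c-ab)^2}{1-\eta^2b^2}\le a^2+\eta^2\frac{(c-ab)^2}{1-b^2},$$
where the fractions are zero if $b^2=1$. The right-hand side is the value obtained by revealing $x_e$ with probability $\eta^2$, and nothing otherwise. Average over $\eta$, and make this replacement on every edge in turn. In the final model, the squared posterior mean is the indicator that revealed edges connect $u$ to $w$. ∎

**Proof of Lemma 4.1.** This is the usual analysis of subspace iteration [HMT11]. Write $Y^\top Y=O\Sigma^2O^\top$ and $O^\top G=[G_1;G_2]$, with $G_1$ of size $r\times r$. By (T2) and (T4), $\|G_2G_1^{-1}\|\le n^{14}$ with probability at least $1-n^{-10}$.

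Let $x$ be a unit vector orthogonal to the columns of $X_0$, and write $O^\top x=[x_1;x_2]$. Then $G_1^\top\Sigma_1^{2m}x_1=-G_2^\top\Sigma_2^{2m}x_2$. By Jensen's inequality,
$$\|Yx\|^{2m}\le\|\Sigma^{2m}O^\top x\|\le(1+n^{14})s_{r+1}^{2m}\le(2s_{r+1})^{2m}.\qquad∎$$

**Proof of Lemma 4.3.** Row $i$ of $\widehat\Phi$, denoted $w$, minimizes $\|Y^\top(e_i-w)\|^2+\tau^2\|w\|^2$. The oracle choice $Pe_i$ has residual
$$\|Y^\top(I-P)e_i\|=\|(Y-M)^\top(I-P)e_i\|\le2\Delta\sqrt\nu,$$
so the minimum is at most $5\Delta^2\nu$. Hence $\|w\|\le\sqrt{5\nu_0}$ and $\|Y^\top(e_i-w)\|\le\Delta\sqrt{5\nu}$. It follows that $\|M^\top(e_i-w)\|\le(1+2\sqrt5)\Delta\sqrt\nu$. By (4),
$$(\widehat\Phi Y-M)_{ij}=w^\top(Y-M)e_j-(e_i-w)^\top MQe_j .$$
Its absolute value is at most $(1+3\sqrt5)\Delta\sqrt{\nu\nu_0}\le8\Delta\sqrt{\nu\nu_0}$. ∎

### B.1 Proof of Proposition 4.1

In this proof only, $(M_t,W_t,B_t)$ means $(M,W,U)$ for odd $t$ and $(M^\top,W^\top,V)$ for even $t$. For $t\ge1$ we have $\|X_t\|\le1$, $\|S_t\|\le1/\lambda$, and
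$$I-X_tX_t^\top=\lambda^2(Z_tZ_t^\top+\lambda^2I)^{-1}. \tag{5}$$

**Residuals stay small.** We claim that, for all $t\ge0$,
$$Y_{t+1}(I-X_tX_t^\top)Y_{t+1}^\top\preceq\lambda^2I. \tag{6}$$
For $t=0$ this is (3). If it holds for $t-1$, then $Z_tZ_t^\top+\lambda^2I\succeq Y_tY_t^\top$. Therefore $Y_t^\top(Z_tZ_t^\top+\lambda^2I)^{-1}Y_t\preceq I$, and (5) gives (6).

Put $\Phi=X_JX_J^\top$ and $\Psi=X_{J-1}X_{J-1}^\top$. Both lie between $0$ and $I$, and $J$ is odd. Hence (6) and $\|W\|\le\delta$ give
$$\|(I-\Phi)M\|\le3\delta,\qquad\|M(I-\Psi)\|\le3\delta. \tag{7}$$

**The filters become incoherent.** We can write $X_t=B_tA_t+W_tX_{t-1}S_t$, where $A_t=B_t^\top M_tX_{t-1}S_t$ satisfies $\|A_t\|\le1+\delta/\lambda=3/2$. Iterating,
$$X_t=\sum_{k=0}^{t-1}\big(W_t\cdots W_{t-k+1}B_{t-k}\big)A_{t-k}S_{t-k+1}\cdots S_t+W_t\cdots W_1X_0S_1\cdots S_t .$$
The matrix in parentheses is a block of $N^kB$. After multiplication by $W_{t+1}$, it is a block of $N^{k+1}B$. By regularity, the $k$th term has row norms at most $\frac32\sqrt\nu\,2^{-k}$. The last term has operator norm at most $2^{-t}$, which is at most $\sqrt\nu$ for $t\ge J-1$. Multiplication by $W_{t+1}$ multiplies each of these bounds by $\delta$. Thus, for $t\in\{J-1,J\}$,
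$$\|X_t\|_{2,\infty}\le4\sqrt\nu,\qquad\|W_{t+1}X_t\|_{2,\infty}\le4\delta\sqrt\nu. \tag{8}$$

**Stochastic term.** The error is $\Phi Y-M=\Phi W-D$, with $D=(I-\Phi)M$. Since $\Phi W=X_J(W^\top X_J)^\top$, (8) gives $\|\Phi W\|_\nu\le16\delta$.

**Bias.** Insert the right filter $\Psi$ and use (4):
$$D=(I-\Phi)P\,M(I-\Psi)+(I-\Phi)Z_JX_{J-1}^\top-(I-\Phi)WX_{J-1}X_{J-1}^\top .$$
We bound the row norms of the three terms.

- The rows of $(I-\Phi)P$ have norm at most $5\sqrt\nu$. By (7), the first term contributes $15\delta\sqrt\nu$.
- We have $(I-\Phi)Z_J=\lambda^2X_JS_J^\top$. By (8), the second term contributes $8\delta\sqrt\nu$.
- By (8), both $WX_{J-1}$ and $\Phi WX_{J-1}$ have rows of norm at most $4\delta\sqrt\nu$. The third term contributes $8\delta\sqrt\nu$.

Hence $\|D\|_{2,\infty}\le31\delta\sqrt\nu$. Since $D=DQ$, we get $\|D\|_\infty\le31\delta\nu$. The same identity and (7) give $\|D^\top\|_{2,\infty}\le3\delta\sqrt\nu$. Thus $\|D\|_\nu\le31\delta$, and the total error is at most $47\delta$.

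**Exact solution.** Let $X_0$ consist of the top $r$ right singular vectors of $Y$, scaled by $(1-\lambda^2/s_i^2)_+^{1/2}$. Since $s_{r+1}\le\delta<\lambda$, condition (3) holds. By (5), $X_tX_t^\top$ is the solution of (Pen) for every odd $t$. ∎

### B.2 Proof of Lemma 4.2

Put $\delta_*=\Delta\sqrt{\nu\ell/q}+\varsigma\sqrt{n/q}$. Each concentration bound below is applied with failure probability $n^{-15}$.

**Operator norm.** For the part of $W$ containing $E$, apply (T1) with $R=\nu\Delta/q$ and $v=\nu\Delta^2/q$. Since $\nu\ell\le q$, its norm is at most $C\Delta\sqrt{\nu\ell/q}$.

Next, $nq\ge\ell$, so all rows and columns of $\xi$ have at most $Cnq$ ones, with the stated probability. Given $\xi$, (T3) and (T2) bound the Gaussian part by $C(\varsigma/q)(\sqrt{nq}+\sqrt\ell)$. Hence $\|N\|=\|W\|\le C\delta_*$.

**One row.** Let $w$ be a row of $N$, and let $X$ be a fixed matrix with at most $2\rho^2$ columns. We claim that
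$$\|w^\top X\|\le C\delta_*\big(\|X\|_{2,\infty}+\sqrt\nu\,\|X\|\big). \tag{9}$$
For the part containing $E$, apply (T1) with $R=\nu\Delta\|X\|_{2,\infty}/q$ and $v=\nu\Delta^2\|X\|_{2,\infty}^2/q$.

For the Gaussian part, let $X_\xi$ consist of the sampled rows of $X$. Applying (T1) to $X_\xi^\top X_\xi$ gives $\|X_\xi\|^2\le C(q\|X\|^2+\ell\|X\|_{2,\infty}^2)$. Given $\xi$, (T2) bounds this part by
$$C\frac\varsigma q\sqrt{\rho^2+\ell}\,\|X_\xi\|\le C\varsigma\sqrt{\frac nq}\Big(\sqrt\nu\,\|X\|+\sqrt{\frac{\nu\ell}q}\,\|X\|_{2,\infty}\Big).$$
This proves (9).

**Powers.** Obtain $N^{(i)}$ by zeroing row and column $i$ of $N$, and $B^{(i)}$ by zeroing row $i$ of $B$. Put
$$F_k=N^kB,\qquad F_k^{(i)}=(N^{(i)})^kB^{(i)},\qquad D_k=\max_i\|F_k-F_k^{(i)}\|.$$
The matrix $F_k^{(i)}$ is independent of $w_i=Ne_i$. Take $d=C\delta_*$ with $C$ large enough. With probability at least $1-n^{-10}$, we have $\|N\|\le d$, and (9) holds with factor $d$ for all pairs $(w_i,F_k^{(i)})$ with $k<J$.

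Row $i$ of $F_k^{(i)}$ vanishes. Consequently $\|F_k\|_{2,\infty}\le D_k$ and $\|F_k^{(i)}\|_{2,\infty}\le2D_k$. Also $\|F_k^{(i)}\|\le d^k$. Since $N-N^{(i)}=e_iw_i^\top+w_ie_i^\top$,
$$F_{k+1}-F_{k+1}^{(i)}=N(F_k-F_k^{(i)})+e_iw_i^\top F_k^{(i)} .$$
Therefore $D_{k+1}\le3dD_k+\sqrt\nu\,d^{k+1}$. As $D_0\le\sqrt\nu$, induction gives $D_k\le\sqrt\nu\,(4d)^k$. Thus $W$ is $\delta$-regular for all $\delta\ge4d$. ∎

### B.3 Proof of Theorem 4.1

Condition on the stages before $k$, and suppose $\|M_{k-1}-M\|_\nu\le\Delta_{k-1}$. Batch $k$ is independent of these stages. Thus $Y-M$ has the form in Lemma 4.2, with
$$E=M-M_{k-1},\qquad q=f_kp,\qquad\varsigma^2=\sigma^2/f_k.$$
Since $f_k\ge1/(2K)$, the sample condition gives $q\ge(100C_0)^2\nu\ell$. Hence $Y-M$ is $\delta_k$-regular with probability at least $1-n^{-10}$.

On this event $s_{r+1}(Y)\le\delta_k$, so Lemma 4.1 supplies (3). Proposition 4.1 then gives $\|M_k-M\|_\nu\le\Delta_k$. The total failure probability is at most $2Kn^{-10}\le n^{-8}$, because $K\le n$.

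Finally, $\Delta_k=\Delta_{k-1}/2+50C_0\sigma\sqrt{n/p}/f_k$, and
$$\sum_{j<K}\frac{2^{-j}}{f_{K-j}}\le2\sum_{j\ge0}2^{-j}(j+1)(j+2)=32 .$$
This bounds $\Delta_K$. The bound for $\widetilde M$ follows from Lemma 4.3. ∎

### B.4 Proof of Theorem 4.2

In both cases we arrange that $2^{-K}\Delta_0\le C\sigma\sqrt{n/p}$. The three bounds then follow from Theorem 4.1 and $\operatorname{rank}(M_K-M)\le2r$.

**Case 1.** Since $M=PMQ$, we have $\|M\|_\nu=\|M\|\le\Delta_0$. The running time was computed in Section 3.

**Case 2.** Split the data with weights $1/2,1/2$. Let $(\Omega',y')$ be the first half, which has sampling probability $q=p/2$, and put $\epsilon=2\sqrt2\,\sigma n$. By (T2), $M$ is feasible, except with probability $e^{-n^2/2}$, for
$$\min\big\{\|X\|_*:\ \|\Pi_{\Omega'}(X-y')\|_F\le\epsilon\big\}.$$
Let $M_0$ be a solution with error at most $\epsilon$ in both the objective and the constraint. The ellipsoid method finds one in time polynomial in $n$ and $\log(2+\|\Pi_{\Omega'}y'\|_\infty/\sigma)$. We need only the crude bound $\|M_0-M\|_F\le Cn\epsilon$, which we prove by the method of [CP10, G11, C15].

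Define $\mathcal PX=PX+XQ-PXQ$ and $\mathcal P^\perp=\mathrm{Id}-\mathcal P$. We have $\|\mathcal P(e_ie_j^\top)\|_F^2\le2\nu$. Applying (T1) with $R=v=2\nu/q$ gives $\|q^{-1}\mathcal P\Pi_{\Omega'}\mathcal P-\mathcal P\|\le1/2$ with probability at least $1-n^{-10}$. Since $q\ge1/n$, for all $X$,
$$\|\mathcal PX\|_F\le\sqrt{2n}\,\|\Pi_{\Omega'}\mathcal PX\|_F. \tag{10}$$

For the analysis only, split $\Omega'$ into $h=\lceil3\log_2n\rceil$ independent masks $\Omega'_k$ of probability $q'=q/h$. Put
$$E_0=UV^\top,\qquad W_k=(q'^{-1}\Pi_{\Omega_k'}-\mathrm{Id})E_{k-1},\qquad E_k=-\mathcal PW_k .$$
By Lemma 4.2 with $\varsigma=0$, each $W_k$ is $\delta$-regular for $\delta=\|E_{k-1}\|_\nu/100$, except with probability $n^{-10}$. Each of $PW_k$, $W_kQ$ and $PW_kQ$ then has $\|\cdot\|_\nu$-norm at most $\delta$. Thus $\|E_k\|_\nu\le2^{-k}$.

The matrix $\Lambda=\sum_{k=1}^h(E_{k-1}+W_k)$ is supported on $\Omega'$ and satisfies
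$$\mathcal P\Lambda=UV^\top-E_h,\qquad\|E_h\|_F\le\frac1{4n},\qquad\|\mathcal P^\perp\Lambda\|\le\frac12,\qquad\|\Lambda\|_F\le2\sqrt n .$$
Let $H=M_0-M$, so that $\|\Pi_{\Omega'}H\|_F\le3\epsilon$. The subgradient inequality for the nuclear norm gives
$$\epsilon\ge\langle UV^\top,H\rangle+\|\mathcal P^\perp H\|_*\ge-6\sqrt n\,\epsilon-\frac{\|\mathcal PH\|_F}{4n}+\frac12\|\mathcal P^\perp H\|_* .$$
By (10), $\|\mathcal PH\|_F\le\sqrt{2n}\,(3\epsilon+\|\mathcal P^\perp H\|_*)$. These two inequalities yield $\|\mathcal P^\perp H\|_*\le31\sqrt n\,\epsilon$, and then $\|H\|_F\le Cn\epsilon$.

Hence $\|H\|_\nu\le n\|H\|_F\le C\sigma n^3$. Apply Theorem 4.1 to the independent second half, with $\Delta_0=C\sigma n^3$ and $K=\lceil3\log_2n\rceil$. ∎

### B.5 Proof of Theorem 4.3

It suffices to prove the bound for each term of the maximum.

**The term $\rho\sqrt\ell$.** Put $b=(\rho,1,\dots,1)^\top$ and $\epsilon^2=\sigma^2\ell/(4np)$. Consider the $n$ matrices $M^i=\epsilon(3\cdot\mathbf 1+e_i)b^\top$. They belong to $\mathcal M(1,\rho)$ because $\rho^2\ge2$. Any two are at entrywise distance $\epsilon\rho$. The Kullback–Leibler divergence between their observation laws is $p\epsilon^2\|b\|^2/\sigma^2\le\ell/2$. By Fano's inequality, for some $i$ the error is at least $\epsilon\rho/2$ with probability at least $1/2-(\log2)/\ell\ge1/4$.

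**The term $\rho^2/L^{3/2}$: construction.** The idea is to make one large entry depend on a long chain of weakly observed blocks. Put $m=\lfloor(n-1)/L\rfloor$, so that $n/(2L)\le m\le n/L$, and put $t^2=\rho^2m/(nL)$.

Index rows and columns from 0. Choose disjoint row blocks $R_1,\dots,R_L$ and disjoint column blocks $K_1,\dots,K_L$, all of size $m$ and avoiding index 0. Define $T$ by

- $T=1$ on $R_l\times K_l$ for $l\le L$, and on $R_l\times K_{l+1}$ for $l<L$;
- $T=t$ on $\{0\}\times K_1$ and on $R_L\times\{0\}$;
- $T_{00}=(-1)^{L-1}t^2$, and $T=0$ elsewhere.

Row 0 equals $t\sum_l(-1)^{l-1}(\text{a row of }R_l)$, so $\operatorname{rank}T\le L\le r$. A unit vector $z$ in the column space takes a constant value $z_l$ on each $R_l$. Moreover, $m\sum_lz_l^2\le1$ and $z_0=t\sum_l(-1)^{l-1}z_l$, and its other coordinates vanish. Its squared coordinates are thus at most $\max(1,t^2L)/m$.

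This quantity is at most $\rho^2/n$, because $\rho^2\ge2L$. That inequality is assumed when $L=1$, and otherwise follows from $\rho^2>4^{L-2}\sqrt n$. The row space is handled in the same way, using that column 0 equals $t\sum_l(-1)^{L-l}(\text{a column of }K_l)$.

Now draw independent uniform signs $\alpha_i,\beta_j$, and set
$$M_{ij}=\theta\,\alpha_i\beta_jT_{ij},\qquad\theta^2=\frac{\sigma^2}{8mp}.$$
Every such matrix belongs to $\mathcal M(r,\rho)$.

**Information carried by an entry.** Apply Lemma 2.1 to the bipartite graph of nonzero entries of $T$. An unobserved entry has $\eta=0$. An observed entry has $\eta=|\tanh(ay_{ij}/\sigma)|$, where $a=\theta|T_{ij}|/\sigma$. For a standard Gaussian $Z$, a change of measure gives
$$\mathbf E\tanh^2\big(a(a+Z)\big)=e^{-a^2/2}\,\mathbf E[\sinh(aZ)\tanh(aZ)]\le e^{-a^2/2}\,\mathbf E[aZ\sinh(aZ)]=a^2 .$$
So edge $(i,j)$ is kept with probability at most $\min\{p,\ T_{ij}^2/(8m)\}$.

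**Counting paths.** We bound the probability that row 0 is connected to column 0. Note that $t^4/m\le\rho^4/n\le16^{L-1}$. The direct edge is kept with probability at most $1/8$ if $L=1$, and at most $p\le1/2$ otherwise.

Any other path crosses all $2L$ blocks, so it has $h\ge2L$ interior vertices. There are at most $m(2m)^{h-1}$ such paths, and each is kept with probability at most $t^4(8m)^{-(h+1)}$. Their total contribution is at most
$$\frac{t^4}{64m}\sum_{h\ge2L}4^{-(h-1)}=\frac{t^4}{12m}16^{-L}\le\frac1{192}.$$
The connection probability is therefore below $9/16$.

By Lemma 2.1, $\mathbf E\big|\mathbf E[\alpha_0\beta_0\mid\text{data}]\big|\le3/4$. Every estimator thus gets the sign of $M_{00}$ wrong with probability at least $1/8$, on average over the signs. On that event, its error is at least
$$\theta t^2=\frac{\sigma\rho^2\sqrt m}{nL\sqrt{8p}}\ge\frac{\sigma\rho^2}{4L^{3/2}\sqrt{np}} .$$
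Some fixed choice of signs attains at least this failure probability. ∎
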